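# Total failure of approachability and the tree property at all successors of singular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a proper class of supercompact cardinals we construct two models of ZFC + GCH. In the first, for every singular $\lambda$ and every regular $\mu\in(\operatorname{cf}\lambda,\lambda)$, the set of points of cofinality $\mu$ is not in $I[\lambda^+]$. In the second, for every singular $\lambda$, approachability fails at $\lambda$ and the tree property holds at $\lambda^+$. This answers two questions of Jakob and Poveda.

## 1. Introduction

Let $E^{\lambda^+}_\mu=\{\rho<\lambda^+:\operatorname{cf}\rho=\mu\}$. A set $S\subseteq\lambda^+$ is in Shelah's ideal $I[\lambda^+]$ if there are a club $E$ and a sequence $\langle a_\xi:\xi<\lambda^+\rangle$ such that every $\rho\in S\cap E$ has a cofinal subset of type $\operatorname{cf}\rho$ whose proper initial segments lie in $\{a_\xi:\xi<\rho\}$. The principle $\mathrm{AP}_\lambda$ says that $\lambda^+\in I[\lambda^+]$.

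**Previous results.** The following were known to be consistent relative to large cardinals.

- Shelah [Sh] obtained $E^{\aleph_{\omega+1}}_{\aleph_1}\notin I[\aleph_{\omega+1}]$. Jakob and Levine [JL] replaced $\aleph_1$ by any prescribed $\aleph_n$, $n\geq1$.
- Jakob [J] obtained $E^{\lambda^+}_\mu\notin I[\lambda^+]$ for all singular $\lambda$ of *countable* cofinality and all regular uncountable $\mu<\lambda$.
- Jakob and Poveda [JP] treated one prescribed pair $(\lambda,\mu)$, with $\operatorname{cf}\lambda$ arbitrary. They also made $\mathrm{AP}_\lambda$ fail at every singular $\lambda$, with $E^{\lambda^+}_\mu\notin I[\lambda^+]$ for *unboundedly many* $\mu<\lambda$. In that model there are no *special* Aronszajn trees at successors of singulars.
- Golshani and Hayut [GH] obtained the tree property on a countable initial segment of the successors of singulars. Adkisson [Ad] extended this to stronger tree properties and to bounded segments of several cofinalities.

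Jakob and Poveda ask whether all $\mu\in(\operatorname{cf}\lambda,\lambda)$ can be handled at once for even one $\lambda$ of uncountable cofinality [JP, Question 5.1]. They also ask whether the tree property can hold at the successor of every singular cardinal [JP, Question 5.4]. Both answers are positive.

**Theorem A.** *If ZFC with a proper class of supercompact cardinals is consistent, then so is ZFC + GCH together with the following: for every singular $\lambda$ and every infinite regular $\mu<\lambda$,*
$$E^{\lambda^+}_\mu\in I[\lambda^+]\iff\mu\le\operatorname{cf}\lambda .$$

**Theorem B.** *Under the same hypothesis, it is consistent with ZFC + GCH that for every singular $\lambda$:*

1. *there are no $\lambda^+$-Aronszajn trees;*
2. *$E^{\lambda^+}_\mu\notin I[\lambda^+]$ for every regular $\mu\in(\operatorname{cf}\lambda,\lambda)$ that is not the successor of a singular cardinal. In particular $\mathrm{AP}_\lambda$ fails.*

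Theorem A is optimal, since GCH proves its right-to-left implication: if $\mu\le\operatorname{cf}\lambda$, then $\lambda^{<\mu}=\lambda$, and any enumeration of $[\lambda^+]^{<\mu}$ is a witness. I do not know whether the conclusions of the two theorems can hold in one model.

**Methods and credit.** The forcing $Q$ of Section 6, and the idea of attaching disjoint sets to its one-point extensions, are adapted from [JP], which builds on [JL]. We also use Magidor products with Gitik's Easton-support ordering [Gi], and Hamkins's lottery sums [Ha]. There are three new ingredients: a product of Prikry-type collapses that leaves no gaps between cardinals, a way to find narrow subsystems of trees (Proposition 7.1(b)), and a transfer of branches from the pure-extension order to the forcing itself (Section 8).

## 2. Preliminaries

Posets are nonempty preorders, and $q\le p$ means that $q$ is stronger. A *cone* is a set $\{q:q\le p\}$. The terms *$\chi$-closed* and *$\chi$-directed closed* refer to families of size less than $\chi$. A poset is *$\chi$-distributive* if every intersection of fewer than $\chi$ dense open sets is dense. A generic filter for such a poset contains a lower bound for each of its subsets of size less than $\chi$.

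We often use *Easton's lemma*: if $L$ is $\chi$-cc and $C$ is $\chi$-closed, then $L$ is $\chi$-cc in $V^C$ and $C$ is $\chi$-distributive in $V^L$.

Let $\lambda$ be singular and $\theta=\operatorname{cf}\lambda$. By [Sh] (see also [E]) there is $d:[\lambda^+]^2\to\theta$ such that

- $d(\alpha,\gamma)\le\max\{d(\alpha,\beta),d(\beta,\gamma)\}$ whenever $\alpha<\beta<\gamma$;
- $\sup_{\gamma<\lambda^+}|\{\alpha<\gamma:d(\alpha,\gamma)\le n\}|<\lambda$ for each $n<\theta$.

A set $B$ is *$d$-bounded* if $d\le n$ on $[B]^2$ for some $n<\theta$. An ordinal is *$d$-approachable* if it has a cofinal $d$-bounded subset. The next lemma is due to Shelah. We include the proof because we use it in extensions that may collapse $\theta$.

**Lemma 2.1.** *Work in any forcing extension, and let $\mu>\theta$ be regular.*

(a) *If $\rho$ is $d$-approachable and $\operatorname{cf}\rho=\mu$, then every cofinal $x\subseteq\rho$ has a cofinal $d$-bounded subset.*

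(b) *Suppose that $\lambda>\mu$ is strong limit, $\lambda^+$ is preserved, and $E^{\lambda^+}_\mu\in I[\lambda^+]$. Then all points of cofinality $\mu$ in some club are $d$-approachable.*

*Proof.* (a) Let $B$ be cofinal and $d$-bounded. Choose increasing cofinal sequences of $\beta_\xi\in B$ and $\alpha_\xi\in x$, for $\xi<\mu$, with $\beta_\xi<\alpha_\xi<\beta_{\xi+1}$. The pair $(d(\beta_\xi,\alpha_\xi),d(\alpha_\xi,\beta_{\xi+1}))$ is constant for unboundedly many $\xi$. The corresponding $\alpha_\xi$ form a $d$-bounded set.

(b) Let $\vec a$ and $E$ be witnesses. Club many $\rho\in E$ have the form $N\cap\lambda^+$, where $d,\vec a\in N\prec H(\lambda^{++})$ and $\lambda\subseteq N$. Take such a $\rho$ of cofinality $\mu$, and a cofinal $x\subseteq\rho$ of type $\mu$ whose proper initial segments are in $N$. Since $2^\mu<\lambda$, all bounded subsets of $x$ are in $N$. Thin out $x$ so that $d(\alpha,\rho)=n$ is constant on $x$.

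By elementarity, for each $\beta\in x$ there is $\gamma_\beta\in(\beta,\rho)$ with $d(\alpha,\gamma_\beta)=n$ for all $\alpha\in x\cap\beta$. Let $\beta'=\min(x\setminus(\gamma_\beta+1))$. Choose a cofinal $y\subseteq x$ on which $d(\gamma_\beta,\beta')=m$ is constant, and such that $\beta_0'<\beta_1$ whenever $\beta_0<\beta_1$ are in $y$. Then $d\le\max\{m,n\}$ on $\{\gamma_\beta:\beta\in y\}$. ∎

## 3. Magidor products

A *Prikry poset* is a poset $(P,\le)$ with a second preorder ${\le^*}\subseteq{\le}$, called *pure extension*. We write $P^*$ for $(P,\le^*)$. Forcing with $P$ refers to $\le$. An ordinary poset is a Prikry poset with ${\le^*}={\le}$.

Let $(X,\trianglelefteq)$ be a preordered set. We say that $P$ *controls* $X$ if for every $p$ and every name $\dot x$ for an element of $X$, there are $q\le^*p$ and $y\in X$ with $q\Vdash\dot x\trianglelefteq y$. Further:

- $P$ *decides* a cardinal $\sigma$ if it controls $(\sigma,=)$.
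- $P$ *bounds* $\sigma$ if it controls $(\sigma,\le)$.
- For regular uncountable $\chi$, $P$ is *$\chi$-good* if it decides $\chi$ and $P^*$ is $\chi$-directed closed.

These properties pass to cones. A poset bounds a regular $\sigma$ if it decides $\sigma$ or has a dense subset of size less than $\sigma$.

Call a pair $(L,R)$ *separated* if, for some regular $\chi$, either $L$ is $\chi$-cc and $R^*$ is $\chi$-closed, or $|L|<\chi$ and $R^*$ is $\chi$-distributive.

**Lemma 3.1.** *Let $(L,R)$ be separated and let $D\subseteq L\times R^*$ be dense open. Then for densely many $r\in R^*$, the set $\{s:(s,r)\in D\}$ is dense in $L$.*

*Proof.* In the first case, choose $(s_\xi,r_\xi)\in D$ with the $r_\xi$ purely decreasing and the $s_\xi$ pairwise incompatible, until the antichain is maximal. This takes fewer than $\chi$ steps. Take a lower bound of the $r_\xi$. In the second case, intersect over $s\in L$ the dense open sets $\{r:\exists s'\le s\ (s',r)\in D\}$. ∎

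**Lemma 3.2.** *In (a) and (b), assume that $R$ controls $X$ and decides $|L|$, and let $\dot x$ be an $L\times R$-name for an element of $X$.*

(a) *The conditions that force $\dot x\trianglelefteq y$ for some $y\in X$ are dense in $L\times R^*$.*

(b) *If $(L,R)$ is separated, then densely many $r\in R^*$ force $\dot x\trianglelefteq\dot y$ for some $L$-name $\dot y$, regardless of the $L$-coordinate. So if $L$ also controls $X$, then $L\times R$ does.*

(c) *Suppose that $L$ is $\chi$-cc, $|L|\le\chi$, and $R$ is $\chi$-good. Let $\dot f$ be an $L\times R$-name for a function from some $\tau<\chi$ to $\chi$. Then densely many $r\in R^*$ force $\dot f$ to equal an $L$-name.*

*Proof.* (a) Given $(s,r)$, take $R$-names $\dot s,\dot z$ such that in $V^R$ we have $\dot s\le s$ and $\dot s\Vdash_L\dot x=\dot z$. Purely extend $r$ to decide $\dot s$ and to force $\dot z\trianglelefteq y$ for some $y$.

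(b) Apply Lemma 3.1 to the set in (a), and define $\dot y$ along a maximal antichain of $L$.

(c) Apply (b) to each $\dot f(\xi)$ in turn, using closure. ∎

Let $\langle\chi_i:i<b\rangle$ be a nondecreasing sequence of regular uncountable cardinals, and let $A_i$ be $\chi_i$-good. Call a limit $\eta\le b$ *long* if $\operatorname{cf}\eta\ge\chi_i$ for all $i<\eta$.

The *Magidor product* $\mathbb P$ consists of the partial functions $p$ on $b$ with $p(i)\in A_i$, such that $\operatorname{dom}p\cap\eta$ is bounded in $\eta$ for every long $\eta$. Put $q\le p$ if

- $\operatorname{dom}q\supseteq\operatorname{dom}p$, and $q(i)\le p(i)$ for all $i\in\operatorname{dom}p$;
- $q(i)\le^*p(i)$ for all but finitely many $i\in\operatorname{dom}p$.

Put $q\le^*p$ if there are no exceptions in the second clause. Subscripts, as in $\mathbb P_{[a,c)}$ and $p_{<i}$, denote restrictions. We have $\mathbb P\cong\mathbb P_{<i}\times\mathbb P_{\ge i}$ in both orders. The poset $\mathbb P^*_{[a,c)}$ is $\chi_a$-directed closed: we always take lower bounds coordinatewise, on the union of the domains.

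Call the product *admissible* if

- **(P1)** $A_i$ decides $|\mathbb P_{<i}|$ for every $i$;
- **(P2)** $(\mathbb P_{<i},\mathbb P_{\ge i})$ is separated for every successor $i<b$.

Then $(\mathbb P_{[a,i)},\mathbb P_{[i,c)})$ is also separated for successor $i$. Admissibility is preserved when one factor is replaced by a cone.

**Lemma 3.3.** *In an admissible product, if $A_i$ controls $X$ for all $i\in[a,c)$, then $\mathbb P_{[a,c)}$ controls $X$. In particular, $\mathbb P_{[a,c)}$ is $\chi_a$-good.*

*Proof.* Let $D\subseteq\mathbb P_{[a,c)}$ be open and let $i\in(a,c)$ be a successor. Say that $q$ *captures $D$ at $i$* if, whenever $r\in D$ and $r_{\ge i}\le^*q_{\ge i}$, there is $s\le r_{<i}$ with $s\cup q_{\ge i}\in D$. This property persists under pure extension.

Capturing can be arranged by purely extending only the coordinates $\ge i$. To see this, apply Lemma 3.1 to the set of conditions of $\mathbb P_{[a,i)}\times\mathbb P^*_{[i,c)}$ that either lie in $D$ or have no extension in $D$ in that order.

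We prove the lemma by induction on $c$, for all $a$ and $X$. The case $c=a+1$ is clear. If $c=i+1$ with $i>a$ a successor, use Lemma 3.2(b). Otherwise $c\in\{\eta,\eta+1\}$ for a limit $\eta>a$. By Lemma 3.2(b), (P1) and the induction hypothesis, it suffices to treat all sufficiently large successors $a<\eta$. So assume that $\eta$ is long or that $\operatorname{cf}\eta<\chi_a$.

Fix $p$ and $\dot x$, and let $D$ be the set of conditions forcing $\dot x\trianglelefteq y$ for some $y$. There are $q\le^*p$ and a set $\Gamma\subseteq(a,\eta)$ of fewer than $\chi_a$ successor ordinals, with no largest element, such that
$$q\text{ captures }D\text{ at every }i\in\Gamma,\qquad \operatorname{dom}q\cap\eta\subseteq\sup\Gamma. \tag{3.1}$$
If $\operatorname{cf}\eta<\chi_a$, take $\Gamma$ cofinal in $\eta$ and use closure. If $\eta$ is long, choose increasing successors $i_n<\eta$ and purely decreasing $q_n$, for $n<\omega$, such that $q_n$ captures $D$ at $i_n$ and $\operatorname{dom}q_n\cap\eta\subseteq i_{n+1}$. Then take a lower bound.

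For $i\in\Gamma$, let $\varphi_i$ be the $\mathbb P_{[a,i)}$-statement "$s\cup q_{\ge i}\in D$ for some $s$ in the generic filter". Let $\dot y_i$ name a bound for $\dot x$ forced by one such $s\cup q_{\ge i}$, or an arbitrary element of $X$ if $\varphi_i$ fails. By induction and closure there is $q'\le^*q$, differing from $q$ only below $\sup\Gamma$, such that for each $i\in\Gamma$ the condition $q'_{<i}$ decides $\varphi_i$ and forces $\dot y_i\trianglelefteq y_i$ for some $y_i\in X$.

Take $r\le q'$ in $D$. If $c=\eta+1$, then by (P1) and Lemma 3.2(a) we can take this extension to be pure at coordinate $\eta$. Hence $r_{\ge i}\le^*q_{\ge i}$ for some $i\in\Gamma$. By capturing, some extension of $q'_{<i}$ forces $\varphi_i$. So $q'_{<i}\Vdash\varphi_i$, and therefore $q'\Vdash\dot x\trianglelefteq y_i$. ∎

## 4. The collapse $A(\mu,\kappa)$

Call a Prikry poset *tame* if, for every regular $\sigma$, there are densely many conditions whose cones bound $\sigma$. A tame $\mu$-good poset preserves the property of having cofinality at least $\mu$. Indeed, for regular $\sigma\ge\mu$, in such a cone we can bound fewer than $\mu$ names for ordinals below $\sigma$ one after another.

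Let $\mu$ be regular and uncountable, and let $\kappa>\mu$ be supercompact. For $\alpha<\kappa$, let $f(\alpha)$ be the least cardinal $\beta\in[\alpha,\kappa)$ such that $\alpha$ is not $\beta$-supercompact. Put $f(\alpha)=\alpha$ if there is none. A *stage* is an inaccessible $\alpha\in(\mu,\kappa)$ closed under $f$.

For a stage $\alpha$, let $S_\alpha$ be the disjoint union of all tame $\alpha$-good Prikry posets in $V_{f(\alpha)}$. This poset is tame and $\alpha$-good. Let $P$ be the Magidor product of the $S_\alpha$ in increasing order, with $\alpha$ as the cardinal attached to $S_\alpha$. The long limits are the inaccessible limits of stages, so $P$ has Easton support.

The part of $P$ below a stage $\alpha$ has size at most $\alpha$, and size less than $\alpha$ unless $\alpha$ is a limit of stages. So $P$ is admissible, and hence $\mu$-good. The usual $\Delta$-system argument at the Mahlo cardinal $\kappa$ shows that $P$ is $\kappa$-cc. With Lemma 3.2(c), this shows that $\kappa$ remains inaccessible in $V^P$.

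For regular $\sigma$, every factor with at most one exception either decides $\sigma$ or has size less than $\sigma$. Passing to a cone in the exceptional factor and applying Lemma 3.3, we see that $P$ is tame.

Define
$$A(\mu,\kappa)=P*\dot{\operatorname{Coll}}(\mu,{<}\kappa),$$
using names in $V_\kappa$. Put $(p',\dot c')\le^*(p,\dot c)$ if $p'\le^*p$ and $p'\Vdash\dot c'\le\dot c$. The definition depends only on $\mu$ and $V_\kappa$, so it is unchanged by $\kappa$-closed forcing.

If a cone of $P$ controls $X$, so does the corresponding cone of $A(\mu,\kappa)$. To see this, first strengthen $\dot c$ so that the given name is reduced to a $P$-name. In particular, $A(\mu,\kappa)$ is $\mu$-good and tame.

**Lemma 4.1.** *Let $A$ be $A(\mu,\kappa)$ or $\operatorname{Coll}(\mu,{<}\kappa)$.*

(a) *$A$ is $\mu$-good, forces $\kappa=\mu^+$, and gives every regular cardinal in $[\mu,\kappa)$ cofinality $\mu$.*

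(b) *Let $j:V\to M$ have critical point $\kappa$, with ${}^\kappa M\subseteq M$, and let $g$ be $A^*$-generic. In $V[g]$ there is a $\mu$-directed closed poset of size at most $|j(\kappa)|$ which forces that $j$ lifts to $V[g]$.*

(c) *$A$ and $A^*$ are $\kappa$-cc and have size $\kappa$.*

*Proof.* For the Levy collapse, take $P$ trivial in what follows. Part (a), the size of $A$ and the chain condition of $A$ follow from the discussion above.

For (b), write $j(P)=P\times P^+$, where $P^+$ is $\kappa$-good in $M$. An element of $\operatorname{Coll}(\mu,{<}\kappa)$ is coded by a function from $\mu$ to $\kappa$. So by Lemma 3.2(c), a dense subset of $j(A)^*$ consists of the conditions
$$(p\cup p^+,\ \dot c\cup\dot c^+),$$
where $(p,\dot c)\in A$, $p^+\in P^+$, and $\dot c^+$ is a $j(P)$-name for an element of $\operatorname{Coll}(\mu,[\kappa,j(\kappa)))$. Sending such a condition to $(p,\dot c)$ is a projection onto $A^*$. The quotient by $g$ adds a $j(A)^*$-generic filter containing $g=j[g]$, so it lifts $j$.

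A directed subset of the quotient of size less than $\mu$ lies in $V$, and hence in $M$. Its $A$-parts have a lower bound in $g$, and its $P^+$-parts have a pure lower bound. Together these force that the union of the $\dot c^+$ is a condition. This gives a lower bound in the quotient.

Finally, let $Z$ be a maximal antichain of $A^*$. By the projection, $Z$ is predense in $j(A)^*$. Since $Z\subseteq j(Z)$, we get $Z=j(Z)$, so $|Z|<\kappa$. ∎

## 5. The two models

By Apter [Ap], one can force every supercompact $\kappa$ to be *indestructible*, meaning that it stays supercompact after any $\kappa$-directed closed forcing. So assume there is a proper class of such cardinals. We may also assume that no inaccessible is a limit of them. Otherwise pass to $V_\Omega$, for the least inaccessible $\Omega$ such that $V_\Omega$ has a proper class of them.

Let $\mu_0=\omega_1$, and let $\mu_{i+1}$ be the least indestructible supercompact above $\mu_i$. For limit $\delta$ let $\mu_\delta=\lambda^+$, where $\lambda=\sup_{i<\delta}\mu_i$. Each such $\lambda$ is a singular strong limit above a supercompact, so $2^\lambda=\lambda^+$ by Solovay's theorem [So].

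- For **Theorem A**, let $A_i=A(\mu_i,\mu_{i+1})$ for every $i$.
- For **Theorem B**, do the same, except that $A_\delta=\operatorname{Coll}(\mu_\delta,{<}\mu_{\delta+1})$ for nonzero limits $\delta$.

All factors are computed in $V$. Let $\mathbb P_{<c}$ be their Magidor product with $\chi_i=\mu_i$; there are no long limits. Let $G$ be generic for the class forcing $\mathbb P=\bigcup_c\mathbb P_{<c}$.

We have $|\mathbb P_{<i}|\le\mu_i$ for all $i$. For successor $i$, the poset $\mathbb P_{<i}$ is the product of a poset of size less than $\mu_i$ and a $\mu_i$-cc poset, so it is $\mu_i$-cc. Thus each $\mathbb P_{<c}$ is admissible.

Let $\delta$ be a limit, let $a<\delta$ be a successor, and let $c\ge\delta$. Every $A_i$ bounds $\mu_\delta$, and $|\mathbb P_{<a}|<\mu_\delta$. So Lemmas 3.3 and 3.2(b) give:

**(Bd)** For each $\mathbb P_{<c}$-name $\dot\gamma$ for an ordinal below $\mu_\delta$, densely many $r\in\mathbb P^*_{[a,c)}$ force $\dot\gamma\le\gamma$ for some $\gamma<\mu_\delta$.

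**Lemma 5.1.**

(a) *If $i$ is a successor and $\tau<\mu_i$, then every function $\tau\to\mu_i$ in $V[G]$ lies in $V[G_{<i}]$.*

(b) *$V[G]$ satisfies ZFC + GCH. Its regular uncountable cardinals are the $\mu_i$, and its singular cardinals are the $\sup_{i<\delta}\mu_i$ for limit $\delta$.*

(c) *An ordinal of cofinality at least $\mu_i$ in $V$ has cofinality at least $\mu_i$ in $V[G]$.*

(d) *$\mathbb P_{<i}$ preserves the regularity of $\mu_i$ over every $\mu_i$-closed extension of $V$.*

*Proof.* Every set in $V[G]$ lies in some $V[G_{<c}]$. So (a) follows from Lemma 3.2(c).

*ZFC.* A class forcing is *pretame* if, given set-many uniformly definable dense classes, densely many conditions have the property that each class has a subset predense below that condition. Pretame forcing has a definable forcing relation and preserves the axioms of ZFC other than Power Set [F, §2.2].

Let $D_\xi$, for $\xi<\tau$, be dense open classes. Fix a successor $a$ with $\mu_a>\tau$. Given $p$ and $\xi$, run the $\omega$-step construction for (3.1) with $\eta=\mathrm{Ord}$ and $i_0>a$; the first case of Lemma 3.1 holds for classes by the same proof. This gives $q\le^*p$ with $q_{<a}=p_{<a}$. Every extension of $q$ is pure from some $i\in\Gamma$ on. So by capturing, the set
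$$D_\xi\cap\{s\cup q_{\ge i}:i\in\Gamma,\ s\in\mathbb P_{<i}\}$$
is predense below $q$. By closure we can do this for all $\xi<\tau$ in turn. So $\mathbb P$ is pretame. Power Set follows from (a).

*Cardinals.* Goodness shows that no reals are added. For successor $i$, $\mu_i$ stays regular by (a) and the chain condition. For limit $\delta$, (Bd) and closure show that $\mu_\delta$ has cofinality at least $\mu_a$ for all successors $a<\delta$. Since $\sup_{a<\delta}\mu_a$ is singular, $\mu_\delta$ stays regular. Lemma 4.1(a) now gives (c) and the list of cardinals.

*Part (d).* For successor $i$ use Easton's lemma. For limit $i$, $\mathbb P_{<i}$ is the same admissible product in the closed extension, so the argument just given applies there.

*GCH.* CH holds because no reals are added and $(2^\omega)^V<\mu_1$. By (a) and counting names, $2^{\mu_i}=\mu_{i+1}$. Now let $\lambda=\sup_{i<\delta}\mu_i$, and let $\dot y$ name a subset of $\lambda$. Fix a successor $a<\delta$ and a cofinal $\Gamma\subseteq[a,\delta)$ with $|\Gamma|<\mu_a$. By Lemma 3.2(c) and closure, densely many conditions force, for all $k\in\Gamma$ at once, that $\dot y\cap\mu_k$ equals a specific $\mathbb P_{\le k}$-name in $V_\lambda$. In $V$ there are only $\lambda^+$ sequences of such names. ∎

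For an inner model $W$, a *$(W,\chi)$-ultrafilter on $\nu$* is an ultrafilter on $\mathcal P(\nu)\cap W$ that contains all final segments and is closed under intersections of sequences in $W$ of length less than $\chi$.

**Lemma 5.2.** *Let $a<\delta$, with $\delta$ a limit, and put $\lambda=\sup_{i<\delta}\mu_i$. Let $H$ be $\mathbb P^*_{[a,\delta]}$-generic, and let $W$ be $V[H]$ or a $\mathbb P_{<a}$-generic extension of $V[H]$. Then $\lambda$ is strong limit in $W$ and $\lambda^+$ is preserved. Moreover, for each successor $k\in(a,\delta)$, writing $W_k=V[H_{\ge k}]$:*

(a) *$\mu_k$ is regular in $W$, and $W$ is an extension of $W_k$ by a $\mu_k$-cc poset of size $\mu_k$.*

(b) *In $W_k$ there are $\mu_k$-directed closed posets $C_k$ and $C'_k$, with $|C_k|<\lambda$, which add over $W$ a $(W,\mu_{k+1})$-ultrafilter on $\mu_{k+1}$ and on $\lambda^+$, respectively.*

*Proof.* The forcing below coordinate $k$ is $\mu_k$-cc of size $\mu_k$ by Lemma 4.1(c), and the rest is $\mu_k$-closed. Easton's lemma gives (a) and the assertions about $\lambda$ and $\lambda^+$.

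The cardinal $\nu=\mu_{k+1}$ is supercompact in $V[H_{>k}]$. In that model let $j$ be the ultrapower embedding by a normal measure on $\nu$, or by a normal fine measure on $\mathcal P_\nu(\lambda^+)$. Apply Lemma 4.1(b) there to get $C_k$ or $C_k'$, respectively. The lifted embedding extends to $W$, because the remaining forcing has size less than $\nu$. Derive the ultrafilter from $\nu$ or from $\sup j[\lambda^+]$, respectively. ∎

## 6. Non-approachable points

Fix $a<\delta$ with $\delta$ a limit, and put
$$\mu=\mu_a,\qquad\kappa=\mu_{a+1},\qquad\lambda=\sup_{i<\delta}\mu_i,\qquad L=\mathbb P_{<a}.$$
Assume that $A_a$ is $A=A(\mu,\kappa)$ and that $\theta=\operatorname{cf}^V\lambda<\mu$. Fix $d\in V$ as in Section 2. Let $H$ be $\mathbb P^*_{[a+1,\delta]}$-generic and let $W=V[H]$. Then $\kappa$ is supercompact in $W$. We work in $W$ until §6.3.

### 6.1. The forcing $Q$

For a successor $k\in(a+1,\delta)$, let $\dot U_k$ name the ultrafilter on $\mu_{k+1}$ added by $C_k$. Define a Prikry poset $O(k)$ with two kinds of conditions:

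- *pairs* $(c,X)$ with $c\in C_k$ and $c\Vdash\check X\in\dot U_k$;
- *atoms* $\beta<\mu_{k+1}$.

In both orders, $(c',X')$ extends $(c,X)$ if $c'\le c$ and $X'\subseteq X$. An atom $\beta$ is a non-pure extension of $(c,X)$ if $\beta\in X$. Atoms have no proper extensions.

The set $X$ in a pair has size $\mu_{k+1}$. The atoms are dense, so $O(k)$ bounds every regular $\sigma>\mu_{k+1}$. It also decides every $\sigma<\mu_{k+1}$: a name partitions the atoms into $\sigma$ pieces, and we can extend $c$ to force one piece into $\dot U_k$. Since $W$ is a $\kappa$-closed extension of $W_k$, the poset $C_k$ is $\kappa$-directed closed in $W$. Hence $O(k)$ is $\kappa$-good.

Recursively choose increasing successors $k_n>a+1$, for $n<\theta$, cofinal in $\delta$, such that the Magidor product $Q$ of the $O(k_n)$, with all $\chi_n=\kappa$, satisfies
$$|Q_{<n}|<\mu_{k_n}\qquad(n<\theta).$$
This is possible because $\lambda$ is a strong limit of cofinality $\theta$. Put $\nu_n=\mu_{k_n+1}$.

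**Lemma 6.1.** *Each $Q^*_{\ge n}$ is $\mu_{k_n}$-distributive. The poset $Q$ is $\kappa$-good and tame, and it bounds $\lambda^+$.*

*Proof.* Work below a condition of $Q^*_{\ge n}$ with full domain. Its atoms cannot change, so only the set $x$ of coordinates carrying pairs matters.

The full product $\prod_{m\in x}C_{k_m}$ belongs to $W_{k_n}$, since $W$ adds no $\theta$-sequences to that model. It is $\mu_{k_n}$-closed there, because $W_{k_n}$ is a $\mu_{k_n}$-closed extension of each $W_{k_m}$, $m\ge n$. By Easton's lemma it is $\mu_{k_n}$-distributive in $W$.

Given fewer than $\mu_{k_n}$ dense open sets $D_\xi$, we can therefore find one $\vec c$ and sequences $\vec X_\xi$ with $(\vec c,\vec X_\xi)\in D_\xi$ for all $\xi$. Intersect the $\vec X_\xi$ coordinatewise. By completeness of the ultrafilters, the result is a condition in every $D_\xi$.

So $Q$ is admissible, and the rest follows from Lemma 3.3. For tameness at $\sigma=\nu_n$, first extend coordinate $n$ to an atom. ∎

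Fix $q_0\in Q$ with full domain and no atoms. Every extension of $q_0$ has only finitely many atoms.

### 6.2. Reflection

**Proposition 6.2.** *In $W$, let $e\in L\times A$ and let $E\subseteq\lambda^+$ be club. There are $\rho\in E$ with $\operatorname{cf}\rho<\kappa$, and $e'\le e$, such that $e'$ forces that $\operatorname{cf}\rho=\mu$ and that $\rho$ is not $d$-approachable.*

*Proof.* Take $\Lambda=\beth_\Lambda$ of cofinality greater than $\kappa$ with $Q,d\in V_\Lambda$. Let $j:W\to M$ be the ultrapower by a normal fine measure on $\mathcal P_\kappa(\Lambda)$, chosen with $j(\kappa)$ minimal. In $M$, $\kappa$ is $\beta$-supercompact for all $\beta<\Lambda$. It is not $\Lambda$-supercompact there, since a witnessing measure would be one in $W$ and would send $\kappa$ below $j(\kappa)$.

Thus $\kappa$ is a stage of $j(P)$, $j(f)(\kappa)=\Lambda$, and $Q$ is a summand at stage $\kappa$. Also $j(L)=L$.

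Work in $M$. Let $J$ be the cone of $j(A)$ below the condition that has $q_0$ at stage $\kappa$ and is otherwise trivial. Its conditions have the form $(p,q,p',\dot c)$, where $p\in P$, $q\le q_0$, and $p'$ lies in the part $P'$ of $j(P)$ above $\kappa$. All stages of $P'$ exceed $\Lambda$. The poset $J$ is $\mu$-good, and it bounds $\lambda^+$ by Lemmas 3.3 and 6.1.

**Claim.** *$L\times J$ forces that the ordinal $\lambda^+$ has no cofinal $d$-bounded subset.*

Suppose $(s_0,r_0)$ forces that $\dot B$ is cofinal and that $d\le n_0$ on $[\dot B]^2$. Write $\preceq$ for the order of $L\times J^*$. Say that a condition *hits* a set $Y\in M$ if it forces $\dot B\cap Y\ne\emptyset$.

*Step 1. For all $(s,r)\le(s_0,r_0)$ and $\alpha<\lambda^+$, some $\preceq$-extension of $(s,r)$ hits a set $Y\subseteq\lambda^+\setminus\alpha$ with $|Y|<\lambda$.*

Let $\dot\gamma$ name $\min(\dot B\setminus\alpha)$. Apply Lemma 3.2(a) twice, first to force $\dot\gamma<\gamma'$ for some $\gamma'<\lambda^+$, and then to decide $d(\dot\gamma,\gamma')=n$. Take $Y=\{\gamma\in[\alpha,\gamma'):d(\gamma,\gamma')\le n\}$.

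*Step 2. There are $(s_1,r_1)\preceq(s_0,r_0)$ and an infinite $\tau<\lambda$ such that, for all $(s,r)\preceq(s_1,r_1)$ and all $\alpha$, Step 1 holds with $|Y|\le\tau$.*

By Lemma 5.1(d) and the elementarity of $j$, $L$ preserves the regularity of $\mu$ over $M^{J^*}$. Since $|L|\le\mu$, it follows that $L\times J^*$ forces $\operatorname{cf}(\lambda^+)\ge\mu>\theta$.

In an extension by $L\times J^*$, let $w(\alpha)$ be the least $M$-cardinality of a set $Y\subseteq\lambda^+\setminus\alpha$ hit by a member of the generic filter. By Step 1, $w:\lambda^+\to\lambda$ is defined everywhere. It is nondecreasing, so it is bounded in $\lambda$. Choose $(s_1,r_1)$ that forces a bound $\tau$ in $L\times J^*$.

Increase $\tau$ so that $|\{\alpha<\gamma:d(\alpha,\gamma)\le n_0\}|\le\tau$ for all $\gamma$. Choose $m<\theta$ such that $\nu_m>\tau$ and the $m$-th $Q$-coordinate of $r_1$ is a pair $(c,X)$. Write $r^\frown\beta$ for the result of replacing this coordinate of $r$ by the atom $\beta$.

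*Step 3. There are $(s_2,r_2)\preceq(s_1,r_1)$, with $m$-th coordinate $(c',X')$, and pairwise disjoint bounded sets $Y_\beta\subseteq\lambda^+$ for $\beta\in X'$, such that $(s_2,r_2{}^\frown\beta)$ hits $Y_\beta$.*

For a condition $(s,(p,q,p',\dot c))$, call $(s,p,q_{<m})$ its *lower part* and $(q_{>m},p')$ its *upper part*. There are fewer than $\nu_m$ lower parts. The poset $R=Q^*_{>m}\times P'^*$ is $\nu_m^+$-distributive. Indeed, given $\nu_m$ dense open sets, use Lemma 3.1 and the closure of $P'^*$ to make all their sections dense in $Q^*_{>m}$, and then apply Lemma 6.1.

Force with $R$ below the upper part of $r_1$. In the extension, recursively choose for $\beta\in X$ a condition $e_\beta\preceq(s_1,r_1{}^\frown\beta)$ and a bounded set $Y_\beta$ lying above all earlier ones, such that $e_\beta$ hits $Y_\beta$ and the upper part of $e_\beta$ is in the generic filter. This is possible by Step 1 and genericity. By distributivity, the sequence of choices belongs to $M$, and its upper parts have a common pure extension $u$.

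Back in $M$, purely extend $(c,X)$ to $(c',X')$ so that the lower part of $e_\beta$ is constant for $\beta\in X'$. Let $(s_2,r_2)$ have this lower part, the coordinate $(c',X')$, and the upper part $u$. For its collapse part, take a name that equals the collapse part of $e_\beta$ whenever the generic atom at coordinate $m$ is $\beta\in X'$. Then $(s_2,r_2)\preceq(s_1,r_1)$, and $(s_2,r_2{}^\frown\beta)\le e_\beta$ for all $\beta\in X'$.

*Step 4.* Take $\alpha<\lambda^+$ above all the $Y_\beta$. By Step 2, some $(s_3,r_3)\preceq(s_2,r_2)$ hits a set $Y\subseteq\lambda^+\setminus\alpha$ with $|Y|\le\tau$. This condition forces $\dot B\cap\alpha\subseteq Z$, where
$$Z=\bigcup_{\gamma\in Y}\{\xi<\gamma:d(\xi,\gamma)\le n_0\}.$$
We have $|Z|\le\tau<\nu_m$. The $m$-th coordinate of $r_3$ is a pair $(c'',X'')$ with $|X''|=\nu_m$, so some $\beta\in X''$ has $Y_\beta\cap Z=\emptyset$. But $(s_3,r_3{}^\frown\beta)$ hits $Y_\beta$. This contradiction proves the Claim.

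Let $\rho=\sup j[\lambda^+]$. Then $\rho\in j(E)$ and $\operatorname{cf}^M\rho=\lambda^+<j(\kappa)$. Extend $j(e)=e$ to a condition $e'\in L\times J$ by placing $q_0$ at stage $\kappa$.

By Lemma 5.1 and Easton's lemma, $L\times A$ keeps $\mu$ regular over $W$. So $L\times j(A)$ keeps $\mu$ regular over $M$. By Lemma 4.1(a) in $M$, $e'$ therefore forces $\operatorname{cf}\rho=\mu$.

If $\rho$ were $j(d)$-approachable in an extension below $e'$, Lemma 2.1(a) would give a cofinal $j(d)$-bounded subset of $j[\lambda^+]$. Its preimage under $j{\restriction}\lambda^+\in M$ would contradict the Claim. The proposition now follows by elementarity. ∎

### 6.3. Proof of Theorem A and Theorem B(2)

Let $\lambda$ and $\mu>\operatorname{cf}\lambda$ be as in either statement, in $V[G]$. By Lemma 5.1(b) and (c), we have $\mu=\mu_a$ and $\lambda=\sup_{i<\delta}\mu_i$, with $\operatorname{cf}^V\lambda<\mu$ and $A_a=A(\mu,\kappa)$. So the assumptions of this section hold.

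By Lemma 2.1(b), it suffices to show that every club in $\lambda^+$ contains a point of cofinality $\mu$ that is not $d$-approachable. By Lemma 5.1(a), every such club lies in $V[G_{\le\delta}]$.

Work in $V$. Suppose $(e,r)\in(L\times A)\times\mathbb P_{[a+1,\delta]}$ forces that $\dot E$ is club. Take the pure generic $H$ with $r\in H$. By (Bd), in $W=V[H]$ we can choose $h:\lambda^+\to\lambda^+$ and conditions $r_\alpha\in H$ such that
$$(e,r_\alpha)\Vdash\dot E\cap[\alpha,h(\alpha)]\ne\emptyset .$$

Apply Proposition 6.2 to the club of limit ordinals closed under $h$, obtaining $\rho$ and $e'$. Fix a cofinal $x\subseteq\rho$ of type less than $\kappa$; then $x\in V$. There is $r'\in H$ below $r$ and all $r_\alpha$ for $\alpha\in x$. Hence $(e',r')\Vdash\rho\in\dot E$.

Over $W$, the condition $e'$ forces:

> $x$ has a cofinal subset of type $\mu$, and has no cofinal $d$-bounded subset.

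By Easton's lemma, $W^{L\times A}$ and $V^{L\times A}$ have the same subsets of $x$. So $e'$ forces this statement over $V$ as well. By Lemma 5.1(a), the rest of $\mathbb P$ adds no subsets of $x$. So by Lemma 2.1(a), $(e',r')$ forces that $\rho\in\dot E$ has cofinality $\mu$ and is not $d$-approachable. ∎

## 7. A criterion for the tree property

A *narrow system* of height $\lambda^+$ consists of an infinite cardinal $\tau<\lambda$, levels $S_\alpha\subseteq\{\alpha\}\times\tau$ for $\alpha<\lambda^+$, and at most $\tau$ transitive relations $<_\epsilon$, such that:

- each $<_\epsilon$ strictly raises levels and linearly orders the $<_\epsilon$-predecessors of any point;
- for all $\alpha<\beta$ there are $x\in S_\alpha$, $y\in S_\beta$ and $\epsilon$ with $x<_\epsilon y$.

A *cofinal branch* is a chain in one of the relations that meets unboundedly many levels.

**Proposition 7.1.** *Let $\lambda$ be a singular strong limit in a model $W$. Suppose that for unboundedly many regular $\mu<\lambda$ there are $W_0$ and $L,C\in W_0$ such that:*

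- *$W$ is an $L$-generic extension of $W_0$;*
- *in $W_0$, $L$ is $\mu$-cc of size at most $\mu$, and $C$ is $\mu$-closed;*
- *$C$ adds over $W$ a $(W,\mu)$-ultrafilter on $\lambda^+$.*

*Then in $W$:*

(a) *every narrow system of height $\lambda^+$ has a cofinal branch;*

(b) *there are no $\lambda^+$-Aronszajn trees.*

The argument for (a) is known; see [MS], [N2] and [LH]. Part (b) is new. Its splitting construction is related to the branch lemma of [MS].

*Proof of (a).* Take $\mu>\sigma=(\tau^+)^W$. For a $(W,\mu)$-ultrafilter $U$ on $\lambda^+$, put
$$b_{\epsilon,\zeta}(U)=\{x:\{\beta:x<_\epsilon(\beta,\zeta)\}\in U\}.$$
These sets are downward closed $<_\epsilon$-chains. By completeness, every level meets one of them.

Force over $W$ with the full-support power $C^\sigma$ computed in $W_0$. By Easton's lemma this adds no sequences of length less than $\mu$. It yields ultrafilters $U_\xi$, for $\xi<\sigma$, in mutually generic extensions of $W$. Choose $\alpha<\lambda^+$ so large that every bounded chain $b_{\epsilon,\zeta}(U_\xi)$ lies below level $\alpha$, and any two distinct chains of this form differ below level $\alpha$.

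By the pigeonhole principle there are $\xi\ne\xi'$, $\epsilon$, $\zeta$ and $x\in S_\alpha$ with $x\in b_{\epsilon,\zeta}(U_\xi)\cap b_{\epsilon,\zeta}(U_{\xi'})$. Below level $\alpha$, both chains consist of the $<_\epsilon$-predecessors of $x$. So they are equal and unbounded. By mutual genericity this chain is in $W$.

*Proof of (b).* Let $T$ be a $\lambda^+$-tree. We may assume $(\alpha,0)\in T_\alpha\subseteq\{\alpha\}\times\lambda$. A *narrow subsystem* of $T$ is a family of sets $Y_\alpha\subseteq T_\alpha$, indexed by an unbounded $I\subseteq\lambda^+$ and with sizes bounded below $\lambda$, such that for $\alpha<\beta$ in $I$ some node of $Y_\alpha$ lies below some node of $Y_\beta$. By (a), it suffices to find one.

Suppose there is none. Choose $\mu>\operatorname{cf}\lambda$ and $W_0,L,C$ as in the hypothesis, and work in $W_0$. There $\lambda$ is a strong limit of some cofinality $\theta<\mu$. Passing to a cone of $L$, assume it is forced that $\dot T$ is such a tree with no narrow subsystem, and that $\dot U$ is an ultrafilter as in the hypothesis. Fix increasing cardinals $\lambda_n\ge\mu$, for $n<\theta$, cofinal in $\lambda$.

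For $Y\subseteq\{\alpha\}\times\lambda$ in $W_0$, let $\Phi(Y)$ be the $L\times C$-statement

> for $\dot U$-almost all $\gamma$, the predecessor of $(\gamma,0)$ on level $\alpha$ is in $Y$.

For $Z\subseteq\{\beta\}\times\lambda$ and $\alpha<\beta$, let $Z{\downarrow}\alpha$ be the set of $x$ on level $\alpha$ such that $s\Vdash x<_{\dot T}z$ for some $s\in L$ and $z\in Z$. Then $|Z{\downarrow}\alpha|\le|Z|\cdot\mu$. The following are forced.

1. On each level $\alpha$, $\Phi$ defines an ultrafilter on the sets in $W_0$, and $\Phi(\{\alpha\}\times\lambda_n)$ holds for some $n$.
2. $\Phi(Z)$ implies $\Phi(Z{\downarrow}\alpha)$.
3. If $\Phi(Y)$ and $\Phi(Z)$ hold, with $Y$ on a lower level than $Z$, then some node of $Y$ is below some node of $Z$.

By Easton's lemma, $L\times C$ forces $\operatorname{cf}(\lambda^+)\ge\mu>\theta$. So one $n$ works in (1) for unboundedly many $\alpha$. Using (2) and passing to cones of $L$ and $C$, we may fix an infinite $\nu<\lambda$ such that it is forced that on *every* level, $\Phi(Y)$ holds for some $Y\in W_0$ with $|Y|^{W_0}\le\nu$.

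For each $r\in L\times C$ there is a level $\alpha(r)$ on which there is no $Y$ of size less than $\lambda$ with $r\Vdash\Phi(Y)$. Otherwise choose such a $Y_\alpha$ on every level. Unboundedly many of them have the same size, and by (3) they give a narrow subsystem in an $L$-generic extension.

On level $\alpha(r)$, recursively choose pairwise disjoint sets $Y^r_\xi$ of size at most $\nu$, and conditions $r_\xi\le r$, such that
$$r_\xi\Vdash\Phi(Y^r_\xi)\qquad(\xi<\lambda).$$
At step $\xi$, the union of the earlier sets has size less than $\lambda$, so some extension of $r$ forces that it fails $\Phi$. Extend further to force $\Phi(Y)$ for a specific $Y$ of size at most $\nu$, and subtract the union from $Y$.

Since $\lambda$ is a strong limit of cofinality $\theta$, there is an increasing sequence $\langle C_n:n<\theta\rangle$ of nonempty subsets of $C$, each of size less than $\lambda$, such that:

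- every decreasing sequence in $C_n$ of length less than $\mu$ has a lower bound in $C_n$;
- if $r\in L\times C_n$ and $\xi<\lambda_n^+$, then $r_\xi\in L\times C_n$.

Choose $\beta<\lambda^+$ above $\alpha(r)$ for all $r\in L\times\bigcup_nC_n$, and put $Z_n=\{\beta\}\times\lambda_n$.

Let $r\in L\times C_n$. The set $Z_n{\downarrow}\alpha(r)$ has size at most $\lambda_n$, so it is disjoint from $Y^r_\xi$ for some $\xi<\lambda_n^+$. By (2), $r_\xi\Vdash\neg\Phi(Z_n)$. Thus the conditions that force $\neg\Phi(Z_n)$ in $L\times C$ form a dense open subset of $L\times C_n$. By Lemma 3.1, every element of $C_n$ has an extension $c\in C_n$ such that $(s,c)\Vdash\neg\Phi(Z_n)$ for all $s\in L$.

Recursively choose a decreasing sequence of such conditions $c_n\in C_n$, for $n<\theta$. At limit $n$, first take a lower bound in $C_n$. A lower bound in $C$ of the whole sequence forces $\neg\Phi(Z_n)$ for every $n$. This contradicts (1). ∎

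## 8. Proof of Theorem B(1)

Let $\lambda=\sup_{i<\delta}\mu_i$. We use Proposition 7.1 in an extension by the pure order, and then transfer the branch. Step 2 below is in the spirit of [N1]. Passing to conditions modulo bounded sets, as in Step 3, is a device familiar from work of Sinapova and Unger.

By Lemma 5.1(a), every $\lambda^+$-tree of $V[G]$ has a copy in $V[G_{\le\delta}]$. The factor $A_\delta$ is now a Levy collapse. So it is $\lambda^+$-closed and equal to $A_\delta^*$. Let $V'$ be the extension of $V$ by this factor. In $V'$, $\mathbb P_{<\delta}$ is the same admissible product as in $V$.

Work in $V'$. Suppose that $p_0\in\mathbb P_{<\delta}$, with domain $\delta$, forces that $\dot T$ is a $\lambda^+$-Aronszajn tree with $\dot T_\alpha\subseteq\{\alpha\}\times\lambda$. Fix a successor $a<\delta$ and a cofinal set $\Gamma\subseteq(a,\delta)$ of successor ordinals with $|\Gamma|<\mu_a$.

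Let $K=g\times H$ be generic for $\mathbb P_{<a}\times\mathbb P^*_{[a,\delta)}$, with $p_0\in K$, and put $W=V'[K]$. By Lemma 5.2, Proposition 7.1 applies to $W$.

For a sentence $\varphi$ of the $\mathbb P_{<\delta}$-forcing language over $V'$, write $K\Vdash\varphi$ if some member of $K$ forces $\varphi$ in $\mathbb P_{<\delta}$. By Lemma 3.2(a), $K$ decides in this sense every name for an ordinal below $\mu_a$.

**Step 1: a tree of names.** In $W$, let $T^*_\alpha$ consist of the names that $p_0$ forces to be in $\dot T_\alpha$, modulo the relation $K\Vdash\dot x=\dot y$. Put $[\dot x]<[\dot y]$ if $K\Vdash\dot x<_{\dot T}\dot y$. Every node has exactly one predecessor on each lower level, so $T^*$ is a tree of height $\lambda^+$.

Its levels have size at most $\lambda$. Indeed, given a node $(\alpha,\dot\xi)$, $K$ decides the least $k\in\Gamma$ with $\dot\xi<\mu_k$. By Lemma 3.2(b), $K$ then forces $\dot\xi$ to equal a $\mathbb P_{<k}$-name for an ordinal below $\mu_k$. For each $k$ there are fewer than $\lambda$ such names up to equivalence.

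By Proposition 7.1(b), $W$ contains a sequence $\langle\dot x_\alpha:\alpha<\lambda^+\rangle$ with $[\dot x_\alpha]\in T^*_\alpha$ and $K\Vdash\dot x_\alpha<\dot x_\beta$ for all $\alpha<\beta$.

**Step 2: one condition for each level.** Fix $k\in\Gamma$. For $s\in K_{<k}$ extending $(p_0)_{<k}$, and $\alpha<\beta$, put
$$\alpha<_s\beta\iff s\cup t\Vdash\dot x_\alpha<\dot x_\beta\ \text{ for some }t\in H_{\ge k}.$$
Since $H_{\ge k}$ is a filter, this is a narrow system with one point on each level and at most $\mu_k$ relations. By Proposition 7.1(a), there are $s_k\in K_{<k}$ and an unbounded $<_{s_k}$-chain $I_k\subseteq\lambda^+$.

For $\alpha<\lambda^+$ let $\alpha^k=\min(I_k\setminus(\alpha+1))$. Choose $p_{\alpha,k}\in K$ that extends $s_k$ and forces $\dot x_\alpha<\dot x_{\alpha^k}$.

Let $\bar r=(p_0)_{\ge a}$. The poset $\mathbb P_{<a}$ is $\mu_a$-cc in $V'[H]$. So the set $\{(p_{\alpha,k})_{\ge a}:k\in\Gamma\}$ is covered by a subset of $H$ of size less than $\mu_a$ that lies in $V'[H]$. Hence it has a pure lower bound $r_\alpha\in H$, and we may take $r_\alpha\le^*\bar r$.

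**Step 3: a generic for the original order.** In $V'[g]$ consider three posets of conditions from $\mathbb P_{[a,\delta)}$:

- $R=\{r:r\le\bar r\}$, ordered by $\le$;
- $R^\circ=\{r:r\le^*\bar r\}$, ordered by $\le^*$;
- $R^\infty$, the set $R$ ordered by: $r'\le^\infty r$ if $r'_{\ge k}\le^*r_{\ge k}$ for some $k\in\Gamma$.

The inclusions $R\to R^\infty$ and $R^\circ\to R^\infty$ are projections. They preserve order because an extension has only finitely many non-pure coordinates. And if $k$ witnesses $r'\le^\infty r$, then $r_{<k}\cup r'_{\ge k}$ is a pure extension of $r$ that is $\le^\infty r'$.

Let $H^\infty$ be the $R^\infty$-generic filter induced by $H$. It consists of those $r\in R$ with $r_{\ge k}\in H$ for some $k\in\Gamma$. The two quotients, both in $V'[g][H^\infty]$, are
$$B_1=(H^\infty,\le),\qquad B_2=(H^\infty\cap R^\circ,\le^*).$$

In $W$, assign to each $r\in H^\infty$ a pair $(k,r_{<k})$ with $r_{\ge k}\in H$. There are at most $\lambda$ such pairs. Two conditions with the same pair have a common pure extension in $H^\infty$. So in $W$, both $B_1$ and $B_2$ are unions of $\lambda$ sets of pairwise compatible conditions.

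In particular, $B_1$ is $\lambda^+$-cc in $W$. Therefore some condition of $B_1$ forces that the generic filter contains $r_\alpha$ for unboundedly many $\alpha$. Let $F$ be such a filter, generic over $W$. Then $F$ is $R$-generic over $V'[g]$. So $g\times F$ generates a $\mathbb P_{<\delta}$-generic filter $G'$ over $V'$ containing $p_0$, and $T=\dot T^{G'}$ is Aronszajn in $V'[G']$.

**Step 4: $T$ has a cofinal branch in $W[F]$.** Let $\alpha<\beta$ with $r_\alpha,r_\beta\in F$. We show that $\dot x_\alpha^{G'}<_T\dot x_\beta^{G'}$.

Suppose some $p\in g\times F$ with $p\le p_0$ forces otherwise. Choose $k\in\Gamma$ with $p_{\ge k}\in H$. The conditions $p$, $p_{\alpha,k}$ and $p_{\beta,k}$ all belong to $G'$. So their restrictions below $k$ have a common extension $s$, and $s\le s_k$.

Their restrictions to $[k,\delta)$ all belong to $H_{\ge k}$. Take a common extension $t\in H_{\ge k}$. If $\alpha^k<\beta^k$, let $t$ also extend a witness to $\alpha^k<_{s_k}\beta^k$. Then $s\cup t$ extends $p$ and forces
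$$\dot x_\alpha<\dot x_{\alpha^k}\le\dot x_{\beta^k}\quad\text{and}\quad\dot x_\beta<\dot x_{\beta^k}.$$
So it forces $\dot x_\alpha<\dot x_\beta$, a contradiction. Hence $\{\dot x_\alpha^{G'}:r_\alpha\in F\}$ generates a cofinal branch of $T$.

**Step 5: the branch lies in $V'[G']$.** By the product lemma over $V'[g][H^\infty]$, the model $W[F]$ is a $B_2$-generic extension of $V'[G']$. In $W[F]$, the cardinal $\lambda^+$ is regular, and $B_2\times B_2$ is a union of $\lambda$ sets of pairwise compatible conditions. Hence $B_2\times B_2$ is $\lambda^+$-cc in the inner model $V'[G']$.

A forcing whose square is $\lambda^+$-cc has the $\lambda^+$-approximation property [U, Lemma 2.4], so it adds no new cofinal branch to a tree of height $\lambda^+$. Therefore $T$ has a cofinal branch in $V'[G']$. This contradicts Step 3 and completes the proof of Theorem B. ∎
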